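\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bI{\mathbb{I}}
\def\bE{\mathbb{E}}
\def\PP{\mathrm{P}}
\def\d{\mathrm{d}}
\def\bv{\mathbf{v}}
\def\be{\mathbf{e}}
\def\Pf{\mathrm{Pf}}
\def\Arch{\mathrm{Arch}}
\def\la{\langle}
\def\ra{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{\bfseries The Archimedean limit of\\ random sorting networks of type $B$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sorting network of type $B_n$ is a reduced word for the longest element of the hyperoctahedral group.
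We prove the type $B$ form of the conjectures of Angel, Holroyd, Romik and Vir\'ag, which Dauvergne settled for the symmetric group.
In a uniform random network every particle follows a sine curve, the permutation matrices converge to Archimedean measures,
and the network stays close to a great circle.
The proof rests on a pfaffian formula for the correlation functions of a poissonized shifted tableau of any shape,
which we derive with neutral fermions.
The formula also gives the local limits of the network, both in the bulk and at the reflecting wall.

\par\noindent
\textbf{2020 Mathematics Subject Classification} : Primary 60C05; Secondary 05E10, 20F55.
\par\noindent
\textbf{Key Words and Phrases} : sorting networks, hyperoctahedral groups, shifted tableaux, correlation functions, pfaffians, Archimedean measure.
\end{abstract}

\section{Introduction}

A sorting network on $n$ particles is a reduced word $(a_1,\dots,a_M)$, $M=\binom n2$, for the longest element of $\mathfrak{S}_n$.
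Put $\sigma^A_k=s_{a_k}\cdots s_{a_1}$, and call $x_i(t)=2\sigma^A_{\lfloor Mt\rfloor}(i)/n-1$ the trajectory of the particle $i$.
For a uniform random network, Angel, Holroyd, Romik and Vir\'ag \cite{AHRV} conjectured, and Dauvergne \cite{D} proved, that
\begin{equation}\label{sine}
\max_i\ \sup_{0\le t\le1}\bigl|x_i(t)-x_i(0)\cos\pi t-x_i(\tfrac12)\sin\pi t\bigr|\longrightarrow0
\end{equation}
in probability, and that the empirical measure of the points $(x_i(0),x_i(\frac12))$ converges to the Archimedean measure
\begin{equation}\label{arch}
\Arch(\d x\,\d y)=\frac{\d x\,\d y}{2\pi\sqrt{1-x^2-y^2}},\qquad x^2+y^2<1 .
\end{equation}
His proof uses the local limit of the network, which was constructed in \cite{ADHV,GR} and studied further in \cite{DV}.
The construction in \cite{GR} starts from a determinantal formula for poissonized Young tableaux.

Sorting networks are defined for every finite Coxeter group.
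As far as we know, it has remained open whether \eqref{sine} and \eqref{arch} hold in any family other than the symmetric groups.
For the hyperoctahedral group $B_n$, the networks were put in bijection with shifted tableaux by Kra\'skiewicz \cite{K} and Haiman \cite{H},
and Tenner \cite{T} found the expected number of braid moves.
Shifted tableaux also govern the 132-avoiding networks of \cite{LPS}, whose trajectories are not sine curves.
A network of type $B_n$ can be drawn as a mirror symmetric network on $2n$ particles.
Symmetric networks are very rare, however, so the theorem of \cite{D} says nothing about them.

In another direction, Matsumoto \cite{M} showed that the correlation functions of the shifted Schur measure are pfaffians.
He encoded strict partitions as vectors of an exterior algebra, wrote the weights as matrix elements of exponentials of quadratic operators,
and applied Wick's formula.
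This is the neutral counterpart of the method of Okounkov \cite{O}. Versions with several times appear in \cite{V,P}.

In this paper we use Matsumoto's operators to prove \eqref{sine} and \eqref{arch} in type $B$ (see Theorem \ref{main} and Corollary \ref{maincor}).
Replacing one vacuum vector by the vector of a fixed shape, we obtain a pfaffian formula for a poissonized shifted tableau (see Theorem \ref{corr}).
Away from the wall two of the four blocks of the pfaffian disappear in the limit,
and the network has the same local limit as in type $A$ (see Theorem \ref{local}).
Dauvergne's law for the local speeds, which we quote and do not reprove, then bounds the energy of a trajectory.
The bound equals the least possible energy, and this forces sine curves.
The characterization of the Archimedean limit by its energy is due to Rahman, Vir\'ag and Vizer \cite{RVV}.
To pass from most particles to all of them we use single crossings and long subsequences, following the ideas of \cite{AHRV,D}.

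The last section treats the neighbourhood of the wall.
There the pfaffian structure survives, and a new local limit appears (see Theorem \ref{wall}).

\section{Sorting networks and shifted tableaux}

Let $\bI_n=\{\pm\frac12,\pm\frac32,\dots,\pm(n-\frac12)\}$.
The group $B_n$ consists of the permutations $\sigma$ of $\bI_n$ with $\sigma(-i)=-\sigma(i)$.
For $0\le j\le n-1$, the generator $s_j$ interchanges the two neighbours of $j$ in $\bI_n$, and likewise the two neighbours of $-j$.
The longest element is $w_0(i)=-i$, and its length is $N=n^2$.
A {\it sorting network of type $B_n$} is a reduced word $(a_1,\dots,a_N)$ for $w_0$.
We choose it uniformly and put $\sigma_k=s_{a_k}\cdots s_{a_1}$.
Thus $\sigma_k(i)$ is the position of the particle $i$ after $k$ steps.
Since the word is reduced, any two particles change their order exactly once.

Let $t_1<\dots<t_N$ be the ordered values of $N$ independent uniform points of $[0,1]$, independent of the word.
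The {\it poissonized network} performs the $k$-th step at time $t_k$, and we write $\sigma(t)$ for its state at time $t$.
We extend it to $t\in\bR$ by $\sigma(t+1)=-\sigma(t)$.
Because $w_0$ is central, the rotation $(a_1,\dots,a_N)\mapsto(a_2,\dots,a_N,a_1)$ permutes the networks. Hence for fixed $r$
\begin{equation}\label{stat}
\bigl(\sigma(r+t)\sigma(r)^{-1}\bigr)_{t\in\bR}\quad\text{has the same law as}\quad(\sigma(t))_{t\in\bR}.
\end{equation}
Networks of type $A$ are poissonized on $[0,1]$ in the same way.

We identify a strict partition $\lambda$ with the set of its parts.
Its shifted diagram has the cells $(r,k)$ with $r\le k<r+\lambda_r$, and the cell $(r,k)$ has content $c=k-r$.
Put
$$
\beta_n=(2n-1,2n-3,\dots,1),\qquad \delta_n=(n-1,n-2,\dots,1).
$$
We draw $\beta_n$ shifted and $\delta_n$ unshifted. In $\delta_n$ we define the content to be $c=n+k-r$.
In both diagrams the removable corners have even contents, and we give the corner of content $2j$ the label $j$.
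We also give each cell a depth, $d=2n-k-r$ in $\beta_n$ and $d=n-k-r$ in $\delta_n$.
In the coordinates $(c,d)$ the two diagrams look alike:
the corner $j$ is $(2j,0)$, and the left and upper neighbours of $(c,d)$ are $(c-1,d+1)$ and $(c+1,d+1)$.

A {\it poissonized tableau} $T$ of a diagram is a uniform random filling by numbers in $[0,1]$ which decrease along rows and down columns.
We regard $T(\square)$ as the time at which the cell $\square$ is removed.
The relative order of the entries is a uniform standard tableau, and it is independent of the set of entries.
We associate with $T$ the point process
$$
\Xi=\{(c(\square),T(\square))\}\subset\bZ\times[0,1].
$$

The {\it sliding rule} for $\beta_n$ or $\delta_n$ is as follows.
The smallest entry $t$ lies in a corner, say $j$. Record the letter $j$ at time $t$, and empty that cell.
Move into the empty cell the smaller of its left and upper neighbours, and continue until the cell $(1,1)$ is empty.
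Fill this cell with $+\infty$, and repeat until all the original entries have been recorded.

\begin{thm}[\cite{EG,H}]\label{bij}
Applied to a poissonized tableau of shape $\delta_n$, the sliding rule produces a poissonized uniform network of $\mathfrak S_n$.
Applied to one of shape $\beta_n$, it produces a poissonized uniform network of type $B_n$.
\end{thm}

Indeed, the recorded word is the promotion sequence of the underlying standard tableau, up to reversal.
The cited papers prove that this sequence defines a bijection onto the reduced words; see also \cite{BH}.

\begin{example}
For $n=2$, the tableau with first row $(0.9,\,0.7,\,0.5)$ and second row $(0.2)$ gives the word $(0,1,0,1)$ at the times $0.2,\,0.5,\,0.7,\,0.9$.
\qed
\end{example}

\begin{lem}\label{locality}
Fix $t$. The letter $i$ is unused up to time $t$ if and only if $\Xi$ has no point in $\{2i\}\times[0,t]$.
If $i<i'$ are both unused, then the letters between them up to time $t$, with their times,
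are determined by the points of $\Xi$ in $(2i,2i')\times[0,t]$.
The rule which determines them commutes with translations, and depends neither on $n$ nor on the type.
In type $B$, the letters smaller than an unused letter $i'$ are likewise determined by the points in $[0,2i')\times[0,t]$, by a rule independent of $n$.
\end{lem}

\begin{proof}
Call an entry small if it is at most $t$.
In each slide the empty cell first receives small entries, and once it receives a larger entry no further small entry moves.
So the set of cells with small entries only shrinks, and the motion of the small entries does not depend on the other values.
The corner $i$ holds the least entry of content $2i$, and that entry stays there until it is recorded. This proves the first assertion.
Small entries never cross a diagonal which has no small entry, so the groups separated by such diagonals evolve separately.
Finally, the entries increase with the depth along each diagonal.
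Hence $\Xi$ determines the coordinates $(c,d)$ of the small entries, and in these coordinates the rule is the same for all the diagrams.
\end{proof}

\section{Correlation functions of poissonized shifted tableaux}

In this section $\lambda$ is any strict partition. Put $E(z)=\prod_{b\in\lambda}\frac{z-b}{z+b}$, and for $k\in\bZ$ define
\begin{equation}\label{w}
w_k=\begin{cases}
E(k)/k!, & \text{for } k\ge0,\\
(-1)^k(-k-1)!/E'(-k), & \text{for } -k\in\lambda,\\
0, & \text{otherwise}.
\end{cases}
\end{equation}
Let
\begin{equation}\label{G}
G(k,l)=w_kw_l\,\frac{k-l}{k+l}\qquad\text{for } k+l\ne0 .
\end{equation}
The remaining values are $G(0,0)=1$ and, for $k>0$,
$$
G(k,-k)=2(-1)^k\mathbf 1_{k\in\lambda},\qquad G(-k,k)=2(-1)^k\mathbf 1_{k\notin\lambda}.
$$
We define the kernel by the finite sum
\begin{equation}\label{K}
K\bigl((k,t),(l,t')\bigr)=\sum_{i,i'\ge0}\frac{(-t)^i(-t')^{i'}}{i!\,i'!}\,G(k-i,l-i').
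\end{equation}

\begin{thm}\label{corr}
Let $\rho_m$ be the $m$-th correlation function of the process $\Xi$ for the shifted shape $\lambda$,
taken with respect to counting measure times Lebesgue measure.
For $c_1,\dots,c_m\ge0$ and $1>t_1>\dots>t_m>0$ we have
\begin{equation}\label{pf}
\rho_m\bigl((c_1,t_1),\dots,(c_m,t_m)\bigr)=\prod_{a=1}^m\frac{(-1)^{c_a+1}}2\cdot\Pf\bigl(K(z_a,z_b)\bigr)_{1\le a<b\le2m},
\end{equation}
where $z_{2a-1}=(c_a,t_a)$ and $z_{2a}=(-c_a-1,t_a)$.
\end{thm}

\begin{remark}
For unshifted shapes the process $\Xi$ is determinantal \cite{GR}. We recover the case that we need in Proposition \ref{typeA}.
\qed
\end{remark}

We use the operators of \cite{M}, with a different normalization.
Let $\bv_\mu=\be_{\mu_1}\wedge\dots\wedge\be_{\mu_\ell}$, for $\mu$ strict, be an orthonormal basis of the exterior algebra on $\be_1,\be_2,\dots$.
We denote the inner product by $(\ ,\ )$.
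Let $\psi_k$ be left multiplication by $\be_k$, and let $\psi_k^*$ be its adjoint. Put
$$
\phi_k=\psi_k,\qquad \phi_{-k}=2(-1)^k\psi_k^*\quad(k\ge1),\qquad \phi_0\bv_\mu=(-1)^{\ell(\mu)}\bv_\mu .
$$
Then $\phi_k\phi_l+\phi_l\phi_k=2(-1)^k\delta_{k,-l}$. For $c\ge0$ the operator
\begin{equation}\label{b}
b_c=\phi_c\psi^*_{c+1}=\tfrac12(-1)^{c+1}\phi_c\phi_{-c-1}
\end{equation}
removes a cell of content $c$ from $\mu$ with coefficient $1$, and gives $0$ if this is impossible.
Let $\alpha=\sum_{c\ge0}b_c$. The anticommutation relations give $[\alpha,\phi_k]=\phi_{k-1}$ for all $k\in\bZ$.
So, writing $X(t)=e^{-t\alpha}Xe^{t\alpha}$, we have
\begin{equation}\label{evol}
\phi_k(t)=\sum_{i\ge0}\frac{(-t)^i}{i!}\phi_{k-i},\qquad \psi^*_k(t)=\sum_{i\ge0}\frac{t^i}{i!}\psi^*_{k+i}.
\end{equation}
By a {\it field} we mean a series $\sum_{k\le k_0}\xi_k\phi_k$ with scalar coefficients. Only finitely many of its terms act on a given vector.

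The number $(\bv_\emptyset,e^\alpha\bv_\mu)$ is the number of standard shifted tableaux of shape $\mu$, divided by $|\mu|!$.
Schur's formula \cite[III-8, Ex.~12]{Mac} therefore reads
\begin{equation}\label{schur}
(\bv_\emptyset,e^\alpha\psi_{k_1}\cdots\psi_{k_r}\bv_\emptyset)=\prod_a\frac1{k_a!}\prod_{a<b}\frac{k_a-k_b}{k_a+k_b}.
\end{equation}
It holds for all positive $k_a$, since both sides are antisymmetric. Define
$$
\la X\ra=\frac{(\bv_\emptyset,e^\alpha X\bv_\lambda)}{(\bv_\emptyset,e^\alpha\bv_\lambda)} .
$$

\begin{lem}\label{wick}
For fields $\xi_1,\dots,\xi_{2m}$ we have $\la\xi_1\cdots\xi_{2m}\ra=\Pf(\la\xi_a\xi_b\ra)_{a<b}$.
\end{lem}

\begin{proof}
Write $\bv_\lambda=\theta_1\cdots\theta_r\bv_\emptyset$, where the $\theta$'s are the $\phi_{\lambda_i}$, followed by $\phi_0$ if necessary to make $r$ even.
Conjugation by $e^\alpha$ sends fields to fields, and $e^\alpha\bv_\emptyset=\bv_\emptyset$.
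So the numerator of $\la\xi_1\cdots\xi_{2m}\ra$ is the vacuum expectation of a product of $2m+r$ fields.
By Wick's formula for the vacuum (see \cite[Section 3]{M}), it is the pfaffian of the matrix of pairwise vacuum expectations.
Divide this matrix into blocks according to the $\xi$'s and the $\theta$'s. Then
$$
\Pf\begin{pmatrix}A&B\\-{}^tB&C\end{pmatrix}=\Pf(C)\,\Pf(A+BC^{-1}\,{}^tB),
$$
where $\Pf(C)=(\bv_\emptyset,e^\alpha\bv_\lambda)\neq0$.
The same identity for the two fields $\xi_a,\xi_b$ shows that the $(a,b)$ entry of $A+BC^{-1}\,{}^tB$ is $\la\xi_a\xi_b\ra$.
\end{proof}

\begin{lem}\label{two}
We have $\la\phi_k\phi_l\ra=G(k,l)$ for all $k,l\in\bZ$.
\end{lem}

\begin{proof}
For $k+l=0$ the vector $\bv_\lambda$ is an eigenvector of $\phi_k\phi_l$, with eigenvalue $G(k,l)$.
Let $k+l\ne0$. Both sides are then antisymmetric in $k,l$, and both vanish if $k$ or $l$ is a negative integer outside $-\lambda$.
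For $x\geq1$ and $y\in\lambda$, formula \eqref{schur} gives
$$
\la\psi_x\ra=w_x,\qquad \la\psi_y^*\ra=y!\prod_{b\in\lambda\setminus\{y\}}\frac{y+b}{y-b}=\tfrac12(-1)^yw_{-y}.
$$
Since $\phi_0\bv_\lambda=w_0\bv_\lambda$, this settles the case $l=0$.
Next we add or remove two parts in \eqref{schur}. For $x,x'\ge1$ and $y,y'\in\lambda$ with $x\ne y$, we get
$$
\la\psi_x\psi_{x'}\ra=\la\psi_x\ra\la\psi_{x'}\ra\frac{x-x'}{x+x'},\qquad
\la\psi_x\psi_y^*\ra=\la\psi_x\ra\la\psi_y^*\ra\frac{x+y}{x-y},
$$
$$
\la\psi_y^*\psi_{y'}^*\ra=\la\psi^*_y\ra\la\psi^*_{y'}\ra\frac{y-y'}{y+y'} .
$$
These are the other cases of \eqref{G}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
A tableau is a sequence of removals of cells, together with their times.
So for $t_1>\dots>t_{|\lambda|}$ the density of the whole configuration $\{(c_a,t_a)\}$ is
$(\bv_\emptyset,b_{c_1}\cdots b_{c_{|\lambda|}}\bv_\lambda)/(\bv_\emptyset,e^\alpha\bv_\lambda)$.
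Summing and integrating over $r$ points in a time interval of length $t$ produces the operator $t^r\alpha^r/r!$. Hence
\begin{equation}\label{rho}
\begin{split}
\rho_m&=\frac{(\bv_\emptyset,e^{(1-t_1)\alpha}b_{c_1}e^{(t_1-t_2)\alpha}b_{c_2}\cdots b_{c_m}e^{t_m\alpha}\bv_\lambda)}{(\bv_\emptyset,e^\alpha\bv_\lambda)}\\
&=\la b_{c_1}(t_1)\cdots b_{c_m}(t_m)\ra .
\end{split}
\end{equation}
Now apply \eqref{b}, Lemma \ref{wick}, \eqref{evol} and Lemma \ref{two}, in this order.
\end{proof}

The staircase $\delta_n$ is handled in the same space. Put $\alpha_A=\sum_{c\ge1}b_c$ and
$$
\la X\ra_A=\frac{(\bv_{(n,\dots,2,1)},e^{\alpha_A}X\bv_{\beta_n})}{(\bv_{(n,\dots,2,1)},e^{\alpha_A}\bv_{\beta_n})}.
$$
In type $A$ we define $X(t)$ with $\alpha_A$. Then \eqref{evol} holds for $k\ge1$, provided that we read $\phi_{k-i}$ as $0$ when $k-i\le0$.

\begin{prop}\label{typeA}
Formula \eqref{rho} and Lemma \ref{wick} hold for the shape $\delta_n$, with $\la\ \ra_A$ in place of $\la\ \ra$.
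We have $\la\psi_x\psi_{x'}\ra_A=\la\psi_y^*\psi^*_{y'}\ra_A=0$.
Further $\la\psi_x\psi_y^*\ra_A=0$ for $y\notin\beta_n$, and
\begin{equation}\label{twoA}
\la\psi_x\psi_y^*\ra_A=\frac{(y-1)!}{(x-1)!}\prod_{b\in\beta_n\setminus\{y\}}\frac{x-b}{y-b}\qquad\text{for } y\in\beta_n .
\end{equation}
\end{prop}

\begin{proof}
Encode a partition $\mu\subset\delta_n$ by the set $\{\mu_r+n-r+1\}_{1\le r\le n}$.
Then $\delta_n$ becomes $\beta_n$, the empty partition becomes $(n,\dots,1)$, and $b_c$ removes a cell of content $c$.
So \eqref{rho} is proved as before.
The vector on the left contributes $n$ more fields $\psi_1^*,\dots,\psi_n^*$ to the vacuum expectation in Lemma \ref{wick}.
We include them in the block $C$. The reordering of the indices is even because $2m$ is even.
Finally, \eqref{schur} is replaced by the formula $\prod_{a<b}(k_a-k_b)/\prod_a(k_a-1)!$ of Frobenius for $n$ parts,
and by zero for any other number of parts. This gives the two-point functions.
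\end{proof}

\section{Applications to sorting networks}

\subsection{Limit theorems}

For a uniform network of type $B_n$ and $i\in\bI_n$, put $x_i(t)=\sigma_{\lfloor Nt\rfloor}(i)/n$. Let
$$
p_i=\bigl(x_i(0),x_i(\tfrac12)\bigr),\qquad e(t)=(\cos\pi t,\sin\pi t),\qquad
\Delta_i=\sup_{0\le t\le1}|x_i(t)-p_i\cdot e(t)| .
$$

\begin{thm}\label{main}
As $n\to\infty$, we have $\max_{i\in\bI_n}\Delta_i\to0$ in probability,
and the measure $\frac1{2n}\sum_{i\in\bI_n}\delta_{p_i}$ converges weakly to $\Arch$ in probability.
\end{thm}

The vectors $\mathbf z_k=(\sigma_k(i))_{i>0}\in\bR^n$ are vertices of the permutahedron of type $B_n$. They lie on a sphere centred at the origin.

\begin{cor}\label{maincor}
The following hold in probability as $n\to\infty$.
\begin{enumerate}
\item[(i)] For each $t$, the scaled permutation matrix $\frac1{2n}\sum_i\delta_{(x_i(0),x_i(t))}$ converges to the image of $\Arch$ under
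$(x,y)\mapsto(x,\,x\cos\pi t+y\sin\pi t)$, and its support converges in the Hausdorff metric to the support of that image.
\item[(ii)] There is a random great circle $\mathbf c(t)$, parametrized at constant speed, such that $\max_k\|\mathbf z_k-\mathbf c(k/N)\|_\infty/n\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $|x_i(t)|\le1$, we have $|p_i|\le1+\Delta_i$. So (i) is immediate from the theorem.
For (ii), put $\mathbf a=\mathbf z_0$ and $\mathbf b=\mathbf z_{\lfloor N/2\rfloor}$.
These vectors have the same length, of order $n^{3/2}$, and $\mathbf a\cdot\mathbf b=o(n^3)$ because $\int xy\,\d\Arch=0$.
Orthogonalizing $\mathbf b$ against $\mathbf a$ and restoring its length changes each coordinate by $o(n)$.
With the resulting vector $\mathbf b'$, take $\mathbf c(t)=\mathbf a\cos\pi t+\mathbf b'\sin\pi t$.
\end{proof}

We use the following results on type $A$.
Parts (a) and (b) come from the construction of the local limit in \cite{ADHV,GR}.
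In part (c), the existence of the limit is proved in \cite{DV}, and its law is found in \cite{D}.

\begin{thm}[\cite{ADHV,GR,DV,D}]\label{known}
There is a random family of right-continuous nearest neighbour paths $U(x,\cdot):[0,\infty)\to\bZ$, $x\in\bZ$,
with $U(x,0)=x$ and with $U(\cdot,\tau)$ a permutation of $\bZ$, which has the following properties.
\begin{enumerate}
\item[(a)] For $j=\lfloor n/2\rfloor$, the paths $\tau\mapsto\sigma^A_{\lfloor n\tau\rfloor}(j+x)-j$ converge in distribution to $U(x,\cdot)$,
jointly in $x$, in the Skorokhod topology.
\item[(b)] The mean number of jumps of $U(0,\cdot)$ in $[0,\tau]$ is $8\tau/\pi$.
For each $\tau_0$, almost surely, every finite set lies in a finite interval which $U(\cdot,\tau)$ maps to itself for all $\tau\le\tau_0$.
\item[(c)] The limit $S=\lim_{\tau\to\infty}U(0,\tau)/\tau$ exists almost surely, and it has the density $1/(\pi\sqrt{\pi^2-s^2})$ on $(-\pi,\pi)$.
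\end{enumerate}
\end{thm}

The same process describes type $B$ away from the wall.

\begin{thm}\label{local}
Let $j=j_n\to\infty$ and $j/n\to u\in[0,1)$. For a uniform network of type $B_n$, the paths
$$
\tau\longmapsto\sigma_{\lfloor n\tau/\sqrt{1-u^2}\rfloor}\bigl(j-\tfrac12+x\bigr)-\bigl(j-\tfrac12\bigr),\qquad x\in\bZ,
$$
converge in distribution to $U(x,\cdot)$, jointly in $x$, in the Skorokhod topology.
\end{thm}

\subsection{The proof of Theorem \ref{local}}

We treat the two types together.
In type $B$ we take $\lambda=\beta_n$, $j$ as in the theorem, and $\gamma=n\sqrt{1-u^2}$.
In type $A$ we take $j=\lfloor n/2\rfloor$ and $\gamma=n/2$. Put
$$
f_p=\kappa^{-1}(2\gamma)^p\phi_{2j+p},\qquad f_q^*=\kappa\,(2\gamma)^{-q}\psi^*_{2j+q}.
$$
Here $\kappa=\sqrt j\,|w_{2j}|$ in type $B$. In type $A$ we let $\kappa=1$, and $f_p=0$ for $2j+p\le0$.

\begin{lem}\label{est}
Fix $L$. In both types there is a constant $C$ such that, for large $n$, all $p,p'\le L$ and all $q,q'\ge-L$,
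$$
|\la f_pf_q^*\ra|\le C^{1+|p|+|q|},\qquad
|\la f_pf_{p'}\ra|\le\frac{C^{1+|p|+|p'|}}j,\qquad
|\la f^*_qf^*_{q'}\ra|\le\frac{C^{1+|q|+|q'|}}j .
$$
Moreover $\la f_pf_q^*\ra$ equals $0$ for $q$ even, and equals $\delta_{p,q}$ for $p$ and $q$ odd.
For fixed $p$ even and $q$ odd,
\begin{equation}\label{lim}
\la f_pf_q^*\ra\longrightarrow\frac2\pi\,\frac{(-1)^{(q-p-1)/2}}{q-p}.
\end{equation}
\end{lem}

\begin{proof}
The exact values follow because $\beta_n$ consists of the odd numbers below $2n$.
Put $h_a=(2a-1)!!/(2a)!!$, so that $h_a\sim(\pi a)^{-1/2}$.

In type $B$, the nonzero values of \eqref{w} with $k<2n$ are, for $0\le a<n$,
\begin{equation}\label{wB}
w_{2a}=(-1)^{n-a}h_a\frac{(2n-2a-1)!!}{(2n+2a-1)!!},\qquad
w_{-2a-1}=(-1)^{n-a}h_a\frac{(2n+2a)!!}{(2n-2a-2)!!}.
\end{equation}
Thus $|w_0|=1$, $w_{-1}/w_0=2n$, and
$$
\frac{w_{2a-2}}{w_{2a}}=-\frac{2a}{2a-1}\bigl(4n^2-(2a-1)^2\bigr),\qquad
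\frac{w_{-2a-3}}{w_{-2a-1}}=-\frac{2a+1}{2a+2}\bigl(4n^2-(2a+2)^2\bigr).
$$
Both ratios are at most $8n^2$ in absolute value, and both are $-(2\gamma)^2(1+o(1))$ when $a-j$ is bounded. Also
\begin{equation}\label{rate}
\la b_{2j}\ra=\frac{4j+1}2\,w_{2j}w_{-2j-1}=(4j+1)\,h_j^2\,\frac{(n-j)h_{n-j}}{h_{n+j}}\sim\frac{4\gamma}\pi .
\end{equation}
For $p$ even and $q$ odd, \eqref{G} gives
$$
\la f_pf_q^*\ra=(2\gamma)^{p-q}\,\la b_{2j}\ra\,\frac{w_{2j+p}}{w_{2j}}\,\frac{w_{-2j-q}}{w_{-2j-1}}\,\frac{4j+p+q}{(4j+1)(q-p)},
$$
and \eqref{lim} follows. The ratios and \eqref{rate} also yield, for $p\le L$ and $q\ge-L$,
$$
(2\gamma)^p|w_{2j+p}|\le C^{1+|p|}|w_{2j}|,\qquad (2\gamma)^{-q}|w_{-2j-q}|\le\frac{C^{1+|q|}}{j\,|w_{2j}|}.
$$
We insert these bounds in \eqref{G}.
In the three cases of the lemma, the factor $|k-l|/|k+l|$ is at most $4j+|p|+|q|$, $|p-p'|$ and $1$, respectively.
This proves the estimates when $k+l\ne0$.
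If $k+l=0$, either $p=q$ and $|\la f_pf_p^*\ra|\le1$, or $p+p'=-4j$.
In the latter case $|G|\le2$ and $1=|w_0|\le(3n)^{2j}|w_{2j}|$.
So $|\la f_pf_{p'}\ra|\le2(3n/2\gamma)^{4j}/j$, which is of the required form because $4j\le|p|+|p'|$.

In type $A$ only $\la f_pf_q^*\ra_A$ needs an estimate. For $1\le a\le n$ and $0\le b<n$, formula \eqref{twoA} becomes
$$
\la\psi_{2a}\psi^*_{2b+1}\ra_A=\frac{w'_aw''_b}{2b+1-2a},
$$
where
$$
w'_a=(-1)^a\frac{(2n-2a-1)!!}{(2a-2)!!},\qquad w''_b=(-1)^b\frac{(2b-1)!!}{(2n-2b-2)!!}.
$$
The ratios $w'_{a-1}/w'_a=-(2n-2a+1)(2a-2)$ and $w''_{b+1}/w''_b=-(2b+1)(2n-2b-2)$ are at most $4n^2$ in absolute value.
They are $-(2\gamma)^2(1+o(1))$ when $a-j$ and $b-j$ are bounded.
Finally $w'_jw''_j=4j(n-j)h_jh_{n-j}\sim4\gamma/\pi$. The estimate and \eqref{lim} follow as in type $B$.
\end{proof}

\begin{prop}\label{TV}
Let $\Xi^A$ and $\Xi^B$ be the processes $\{(c(\square)-2j,\gamma T(\square))\}$ for the shapes $\delta_n$ and $\beta_n$, each with its own $j$ and $\gamma$.
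On every bounded window $\Lambda\subset\bZ\times[0,\infty)$, the total variation distance between their laws tends to $0$.
\end{prop}

\begin{proof}
We have $\gamma^{-1}b_{2j+p}=2f_pf^*_{p+1}$.
By \eqref{rho} and Lemma \ref{wick}, the scaled correlation function at $(p_1,\tau_1),\dots,(p_m,\tau_m)$, with $\tau_1>\dots>\tau_m$,
is $2^m\Pf(\la\xi_a\xi_b\ra)$. Here, by \eqref{evol},
$$
\xi_{2a-1}=\sum_{i\ge0}\frac{(-2\tau_a)^i}{i!}f_{p_a-i},\qquad \xi_{2a}=\sum_{i\ge0}\frac{(2\tau_a)^i}{i!}f^*_{p_a+1+i}.
$$
Note that $\la f_q^*f_p\ra=\delta_{p,q}-\la f_pf_q^*\ra$.
By Lemma \ref{est} and dominated convergence, the entries $\la\xi_a\xi_b\ra$ are uniformly bounded on $\Lambda$,
and their limits exist and are the same in the two types.
Hence the scaled functions $\rho_m^A$ and $\rho_m^B$ have the same limit.
By Hadamard's inequality they are bounded by $(C\sqrt m)^m$.

The density for having exactly the points $z_1,\dots,z_m$ in $\Lambda$ is
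$\sum_{r\ge0}\frac{(-1)^r}{r!}\int_{\Lambda^r}\rho_{m+r}(z,z')\,\d z'$.
So the total variation distance is at most
$$
\sum_{m\ge1}\frac{2^m}{m!}\int_{\Lambda^m}|\rho_m^A-\rho_m^B| ,
$$
which tends to $0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The number of steps before time $\tau/\gamma$ is binomial.
Its mean is $n\tau/\sqrt{1-u^2}$ in type $B$, and $(n-1)\tau$ in type $A$.
By the law of large numbers, poissonization is therefore a time change which tends to the identity, locally uniformly.
So both in Theorem \ref{known}(a) and in the present theorem we may use the poissonized network at time $\tau/\gamma$.

Fix $\tau_0$, $\varepsilon>0$ and a finite set $F\subset\bZ$.
By Theorem \ref{known}(b) there is an $L$ such that, with probability at least $1-\varepsilon$,
the process $U$ preserves some interval $I$ with $F\subset I\subset(-L,L)$ up to time $\tau_0+1$.
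By (a), for large $n$ the network of type $A$ preserves such an interval up to time $\tau_0$ with probability at least $1-2\varepsilon$.
The two letters at the ends of the interval are then unused.

By Proposition \ref{TV} we can couple $\Xi^A$ and $\Xi^B$ so that they agree on $[-2L,2L]\times[0,\tau_0]$ with probability $1-o(1)$.
On the intersection of these events, Theorem \ref{bij} and Lemma \ref{locality} show that the corresponding two letters are unused in type $B$,
and that the two networks perform the same steps between them.
So the paths indexed by $F$ coincide up to time $\tau_0$. The theorem now follows from (a).
\end{proof}

\subsection{The trajectory of a typical particle}

From now until the last lines of this section, $x_i(t)=\sigma(t)(i)/n$ denotes the poissonized trajectory, defined for $t\in\bR$.
The quantities $p_i$ and $\Delta_i$ are formed from it.

\begin{prop}\label{typical}
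We have $\bE\bigl[\frac1{2n}\sum_i\Delta_i\bigr]\to0$.
\end{prop}

\begin{proof}
Let $I$ be uniform on $\bI_n$ and independent of the network, and put $Y(t)=x_I(t)$.
By \eqref{stat} the process $Y$ is stationary. It satisfies $Y(t+1)=-Y(t)$ and $\bE Y(t)^2\to1/3$.
Since $\Delta_i\le3$, it is enough to show that $\Delta_I\to0$ in probability.

For a positive integer $R$, put $h=R/n$ and $V(t)=(Y(t+h)-Y(t))/h$.
Let $J_R$ be the number of jumps of $Y$ in $(0,h]$, so that $|V(0)|\le J_R/R$.
We may take $|I|=\lceil nu\rceil-\frac12$ with $u$ uniform on $(0,1)$. Put $g=\sqrt{1-u^2}$.
By Theorem \ref{local} and the mirror symmetry, for fixed $R$,
$$
|V(0)|\longrightarrow|U(0,gR)|/R
$$
in distribution, where $U$ is independent of $u$.
Likewise $J_1$ converges in distribution to the number of jumps of $U(0,\cdot)$ in $[0,g]$, whose mean is $\frac8\pi\bE g=2$.

Each step moves at most four of the $2n$ particles, and the mean number of steps in $(0,1/n]$ is $n$.
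So $\bE J_1\le2$. Together with the convergence in distribution, this shows that $J_1$ is uniformly integrable in $n$.
By stationarity, $J_R/R$ is an average of $R$ variables distributed as $J_1$.
Hence $J_R/R$ and $V(0)$ are uniformly integrable in $n$ and $R$ jointly.

By Theorem \ref{known}(c) and a diagonal argument, we can choose $R=R_n\to\infty$ with $R_n=o(n)$ so that $|V(0)|\to g|S|$ in distribution.
Let $\bar V=\max(-\pi,\min(\pi,V))$. Since $g|S|\le\pi$, we obtain
\begin{equation}\label{energy}
\bE|V(0)-\bar V(0)|\to0,\qquad \bE\bar V(0)^2\to\bE g^2\cdot\bE S^2=\frac23\cdot\frac{\pi^2}2=\frac{\pi^2}3 .
\end{equation}

Define $Z(t)=\frac12\int_{t-1}^t\bar V(r)\,\d r$. Then $Z(t+1)=-Z(t)$, $|Z|\le\pi/2$, and $Z'=\bar V$ almost everywhere.
The same integral with $V$ in place of $\bar V$ equals $\frac1h\int_t^{t+h}Y(r)\,\d r$. Therefore
$$
\sup_t|Y(t)-Z(t)|\le\frac12\int_0^1|V-\bar V|\,\d r+\frac2n\max_{0\le i\le1+1/h}J^{(i)},
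$$
where $J^{(i)}$ is the number of jumps of $Y$ in $(ih,(i+1)h]$.
The first term tends to $0$ in mean by \eqref{energy}. For the second, uniform integrability gives
$$
\PP\Bigl(\max_iJ^{(i)}>\varepsilon n\Bigr)\le\Bigl(2+\frac1h\Bigr)\PP(J_R>\varepsilon n)
\le\frac{2h+1}\varepsilon\,\bE\Bigl[\frac{J_R}R\,;\,\frac{J_R}R>\frac\varepsilon h\Bigr]\to0 .
$$
So $\sup|Y-Z|\to0$ in probability, and in particular $\bE\int_0^1Z^2\to1/3$.

Expand $Z(t)=\sum_{k\text{ odd}}z_ke^{\pi\sqrt{-1}kt}$. By Parseval's identity and \eqref{energy},
$$
\bE\sum_{k\text{ odd}}(k^2-1)|z_k|^2=\frac1{\pi^2}\,\bE\int_0^1(Z')^2-\bE\int_0^1Z^2\longrightarrow\frac13-\frac13=0 .
$$
The Cauchy--Schwarz inequality now gives $\sum_{|k|\ge3}|z_k|\to0$ in probability.
Thus $Y$ is uniformly within $o(1)$ of a curve $p\cdot e(t)$.
Evaluating at $t=0$ and $t=\frac12$ gives $p=p_I+o(1)$, and so $\Delta_I\to0$.
\end{proof}

\subsection{Unimodal subsequences}

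Proposition \ref{typical} still allows a few exceptional particles which cross the whole system quickly. We now exclude them.

A sequence is {\it unimodal} if it first decreases strictly and then increases strictly.
We use two known facts.
First, the recording tableau of Kra\'skiewicz insertion is a bijection from the networks of type $B_n$ onto the standard shifted tableaux of shape $\beta_n$.
Under it, the number of entries at most $k$ in the first row equals the length of the longest unimodal subsequence of $(a_1,\dots,a_k)$ (see \cite{K,L}).
Second, consider a uniform standard tableau of staircase shape with $n$ rows and $M$ cells, and fix $t\in(0,1)$.
The number of entries at most $tM$ in its first row is $n\sqrt{t(2-t)}+o(n)$ in probability.
This is proved in \cite{AHRV}, on the basis of \cite{PR}.

\begin{prop}\label{edge}
For every $\eta\in(0,1)$ there is an $\varepsilon>0$ such that, with probability tending to $1$,
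there are no $i,t,t'$ with $|t-t'|\le1-\eta$, $x_i(t)\ge1-\varepsilon$ and $x_i(t')\le-1+\varepsilon$.
\end{prop}

\begin{proof}
Choose $\varepsilon$ with $1-2\varepsilon>\sqrt{1-\eta^2/4}$, and put $L=\lfloor(1-\varepsilon)n\rfloor$.
A particle as in the statement uses the letters $L-1,\dots,1,0,1,\dots,L-1$ in this order, between the times $t$ and $t'$.
They form a unimodal subsequence of length $2L-1$.
Modulo $1$, every interval of length $1-\eta$ lies in one of finitely many fixed intervals of length $1-\eta/2$.
By \eqref{stat}, it suffices to consider the letters used in $[0,1-\eta/2]$.
By the first fact above, they contain a unimodal subsequence of length $2L-1$ with probability
\begin{equation}\label{firstrow}
\PP\bigl(T(1,2L-1)\ge\eta/2\bigr),
\end{equation}
where $T$ is a poissonized tableau of shape $\beta_n$.

The cells of $\beta_n$ in the columns $k\ge n$ form the staircase $\delta_{n+1}$.
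The restriction of $T$ to them has a density with respect to the law of a poissonized tableau $T'$ of shape $\delta_{n+1}$.
This density is proportional to the volume of the admissible fillings of the other cells.
The entries of the staircase impose only lower bounds on those fillings, so the density is a decreasing function.
The set of admissible fillings of the staircase is closed under pointwise maximum and minimum.
Hence the law of $T'$ satisfies the FKG inequality (see \cite{KR}).
It follows that \eqref{firstrow} is at most $\PP(T'(1,2L-n)\ge\eta/2)$.
By the second fact, with $t=1-\eta/2$, the first row of $T'$ has $n\sqrt{1-\eta^2/4}+o(n)$ entries which are at least $\eta/2$.
This is less than $2L-n$ with probability tending to $1$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

By Propositions \ref{typical} and \ref{edge}, every subsequence has a further subsequence along which the following hold almost surely.
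\begin{enumerate}
\item[(I)] $\frac1{2n}\sum_i\Delta_i\to0$.
\item[(II)] For each $\eta$, the event in Proposition \ref{edge} occurs for all large $n$.
\end{enumerate}
We show that (I) and (II) imply both assertions of the theorem for the poissonized trajectories. This part of the argument is deterministic.

For each $t$, the numbers $x_i(t)$ are exactly the points of $\bI_n/n$.
By (I), every limit point of $\frac1{2n}\sum_i\delta_{p_i}$ therefore projects to the uniform measure on $[-1,1]$ in every direction $e(t)$.
The measure $\Arch$ has this property, and a measure is determined by its projections.
So the empirical measures converge to $\Arch$.

Let $i_n$ maximize $\Delta_i$. Pass to a subsequence along which the closures of the graphs of $x_{i_n}$ converge in the Hausdorff metric on $(\bR/2\bZ)\times[-1,1]$.
Let $\Gamma\subset\bR\times[-1,1]$ be the lift of the limit.
It has a point over every $t$, it contains a point of the form $(t_0,0)$, and it is invariant under $(t,y)\mapsto(t+1,-y)$.
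It suffices to prove that $\Gamma$ is the graph of a function $p\cdot e(t)$.
For then $x_{i_n}$ converges uniformly to this function, and $\Delta_{i_n}\to0$.

\begin{lem}\label{three}
\begin{enumerate}
\item[(i)] Let $(t_a,y_a)\in\Gamma$ for $a=1,2,3$, where $t_1<t_2<t_3<t_1+1$.
There is no $p$ with $|p|<1$ for which the numbers $p\cdot e(t_a)-y_a$ are nonzero and alternate in sign.
\item[(ii)] Let $|p|<1$. If the curve $y=p\cdot e(t)$ contains two points of $\Gamma$ whose times differ modulo $1$, then $\Gamma$ is this curve.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $p$ exists. The same signs occur, with a fixed margin, on a neighbourhood of $p$, and this neighbourhood has positive Archimedean measure.
By (I), for large $n$ it contains a point $p_i$ with $\Delta_i$ smaller than half the margin.
Then the particles $i$ and $i_n$ change their order twice in a time interval of length less than $1$. This is impossible.

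(ii) Suppose that a third point of $\Gamma$, with a third time modulo $1$, is off the curve.
Using the symmetry of $\Gamma$, we move the three times into $[0,1)$.
A small change of $p$ keeps the sign at the third point.
It can give any signs at the first two points, because the two vectors $e(t)$ there are linearly independent. This contradicts (i).
So $\Gamma$ agrees with the curve except possibly at two times modulo $1$.
Repeating the argument with two other times removes the exceptions.
\end{proof}

Suppose first that $|y|<1$ throughout $\Gamma$.
Take points $(t_0,0)$ and $(t_0+\frac12,y)$ of $\Gamma$.
They lie on the curve given by $p=y\,e(t_0+\frac12)$, so Lemma \ref{three}(ii) applies.

Otherwise, after a translation of time and the corresponding rotation of the disc, $\Gamma$ contains $(0,1)$ and $(1,-1)$.
By (II), it contains no point $(t,1)$ with $0<t<2$, and no point $(t,-1)$ with $|t|<1$.
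Let $(t,y)\in\Gamma$ with $0<t<1$.

If $y>\cos\pi t$, choose $t'\in(0,t)$ with $\cos\pi(t-t')<y$, and choose $(t',y')\in\Gamma$. Then $y'<1$.
Take $p=r\,e(t')$ with $r<1$ close to $1$.
At the points $(t',y')$, $(t,y)$, $(1,-1)$ the signs are $+,-,+$, which contradicts Lemma \ref{three}(i).

If $y<\cos\pi t$, choose $t'\in(t,1)$ with $-\cos\pi(t'-t)>y$, and choose $(t',y')\in\Gamma$. Then $y'>-1$.
Take $p=-r\,e(t')$ with $r<1$ close to $1$.
At the points $(0,1)$, $(t,y)$, $(t',y')$ the signs are $-,+,-$, which is again a contradiction.

So $\Gamma$ is the graph of $\cos\pi t$ over $(0,1)$, and in particular $(\frac12,0)\in\Gamma$.
A point $(0,y)\in\Gamma$ with $|y|<1$ would put $\Gamma$ on a curve of amplitude less than $1$, by Lemma \ref{three}(ii).
The point $(0,-1)$ has been excluded already. Hence $\Gamma$ is the graph of $\cos\pi t$ over all of $\bR$.

This proves the theorem for the poissonized network.
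Finally, $\sigma_k=\sigma(t_k)$, where $\max_k|t_k-k/N|\to0$ in probability, and the curves $p_i\cdot e(t)$ are uniformly Lipschitz.
So both assertions hold for the original network as well.
\qed

\section{The limit at the wall}

Theorem \ref{local} requires $j\to\infty$.
The identity in \eqref{rate} holds for every $0\le j<n$, and $\la b_{2j}\ra=N\,\PP(a_1=j)$. So for fixed $j$,
$$
n\,\PP(a_1=j)\longrightarrow(4j+1)h_j^2=1,\ \tfrac54,\ \tfrac{81}{64},\ \dots\qquad(j=0,1,2,\dots).
$$
These numbers approach the bulk value $4/\pi$, but they depend on $j$. Thus the wall has a local limit of its own.

Define $\widehat K$ by \eqref{G} and \eqref{K}, where now $\lambda=\{1,3,5,\dots\}$ and $w_k$ is replaced by
$$
\widehat w_{2a}=\widehat w_{-2a-1}=(-1)^ah_a\quad(a\ge0),\qquad \widehat w_k=0\quad\text{otherwise}.
$$
The series \eqref{K} is now infinite, and it converges absolutely.

\begin{thm}\label{wall}
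There is a point process $\widehat\Xi$ on $\bZ_{\ge0}\times[0,\infty)$ whose correlation functions, for $\tau_1>\dots>\tau_m$, are
$$
\prod_{a=1}^m(-1)^{c_a+1}\cdot\Pf\bigl(\widehat K(z_a,z_b)\bigr)_{1\le a<b\le2m},
$$
where $z_{2a-1}=(c_a,2\tau_a)$ and $z_{2a}=(-c_a-1,2\tau_a)$.
For a uniform network of type $B_n$, the process $\{(a_k,k/n)\}_{k\geq1}$ converges in distribution to the process obtained from $\widehat\Xi$ by the sliding rule.
\end{thm}

\begin{proof}
By \eqref{wB}, $(-1)^n(2n)^kw_k\to\widehat w_k$ for each $k$.
The ratios computed in the proof of Lemma \ref{est} give $(2n)^k|w_k|\le C^{1+|k|}$ for $k\le L$. Hence
$$
(2n)^{k+l}K\bigl((k,\tau/n),(l,\tau'/n)\bigr)\longrightarrow\widehat K\bigl((k,2\tau),(l,2\tau')\bigr),
$$
boundedly on bounded sets. Insert this in \eqref{pf}.
As in Proposition \ref{TV}, the process $\{(c(\square),nT(\square))\}$ converges in total variation on bounded windows, and its limit $\widehat\Xi$ has the stated correlation functions.

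Fix $\tau_0$ and $L$. Let $i_n$ be the least letter greater than $L$ which is unused up to time $\tau_0/n$, with $i_n=n$ if there is none.
We claim that $i_n$ is tight.
Otherwise, along a subsequence, there are $j_n\to\infty$ with $j_n=o(n)$ for which $\PP(i_n>2j_n)$ stays bounded away from $0$.
But the proof of Theorem \ref{local} with $u=0$ gives an unused letter within a bounded distance of $j_n$, with probability as close to $1$ as we wish.
This proves the claim.

In particular $\widehat\Xi$ almost surely has arbitrarily distant even diagonals with no point before time $\tau_0$, so the sliding rule is defined for it.
By Lemma \ref{locality}, outside an event of arbitrarily small probability, the letters at most $L$ up to time $\tau_0/n$
are a function, independent of $n$, of the points in a bounded window.
So the poissonized network converges.
The poissonization is removed as in the proof of Theorem \ref{local}.
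\end{proof}

\begin{remark}
We have not treated type $D$.
There the shifted tableaux count reduced words with a weight depending on the number of letters at the fork of the Coxeter diagram (see \cite{BH}).
So the uniform measure is not described by Theorem \ref{corr}, and the question whether \eqref{sine} holds for it is left open.
\qed
\end{remark}

\end{document}
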